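# Commuting entire functions: a Ritt theorem in finite order and in the Eremenko–Lyubich class

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Throughout, $f^n$ is the $n$-th iterate of $f$ and $J(f)$ is its Julia set.

Fatou and Julia proved that commuting rational maps of degree at least two have the same Julia set. Ritt [Ri] proved that, apart from explicit exceptions, they have a common iterate. The corresponding problems for transcendental entire functions go back to Baker [B1, B2].

1. Which pairs $f,g$ satisfy $f\circ g=g\circ f$?
2. Does $f\circ g=g\circ f$ imply $J(f)=J(g)$?

**Previous results.** A recent survey is [Ku]. Problem 1 has been solved for special or generic $f$:

- Baker [B1] treated $ae^{bz}+c$.
- For $g$ of finite order, Kobayashi [Ko] treated $z+ae^{bz}$, and Zheng and Zhou [ZZ] treated $Q+Re^P$ and $\sin P$ with polynomials $P,Q,R$. See [HVW] for certain solutions of linear differential equations.
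- Ng [Ng] treated a large class of left-prime functions, under conditions on their critical points.

For Problem 2, Baker [B2, Lemma 4.5] settled the case $g=f+c$. The best general result is due to Benini, Rippon and Stallard [BRS], extending Bergweiler and Hinkkanen [BH]: the answer is yes if neither function has a simply connected fast escaping wandering domain.

**New results.** We prove the analogue of Ritt's theorem in two standard classes. Write $M(r,f)=\max_{|z|=r}|f(z)|$. We say that $f$ has *finite order and positive lower order* if $r^c\le\log M(r,f)\le r^C$ for some $c,C>0$ and all large $r$.

**Theorem A.** *Let $f,g$ be commuting entire functions of finite order and positive lower order. Then either $f^m=g^m$ for some $m\ge1$, or there is $c\ne0$ such that*
$$g=f+c\qquad\text{and}\qquad f(z+c)=f(z)+c.$$

The class $\mathcal B$ consists of the transcendental entire functions whose critical and finite asymptotic values form a bounded set.

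**Theorem B.** *Let $f\in\mathcal B$, of any order, and let $g$ be any transcendental entire function commuting with $f$. Then $f^m=g^n$ for some $m,n\ge1$.*

With Baker's lemma for $g=f+c$, these give:

**Corollary.** *In both cases $J(f)=J(g)$.*

The pair $f=z+e^z$, $g=f+2\pi i$ shows that the exception in Theorem A occurs, and that Theorem B fails outside $\mathcal B$. Nothing is assumed about wandering domains or factorizations. To my knowledge, Theorem B is new even when both functions have finitely many singular values. The two problems for completely arbitrary pairs are not settled here.

**Method.** The proof of Theorem A uses the idea by which Cui, Huang and Wang [CHW] showed that exponential hairs are not analytic. Reflection turns closeness to a line into smallness of a holomorphic function. The two-constants theorem spreads this smallness, because it outweighs the growth. Evaluation at points with tame behaviour then gives an exact identity. We apply this scheme to local branches of $g\circ f^{-1}$ in Sections 6 and 7.

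Section 3 adapts Levin's rescaling argument for symmetries of rational Julia sets [Le]. Section 5 uses the approach to Wiman–Valiron theory of Macintyre and of [BeRS]. Newton interpolation of orbits appears in [GV], and common right factors of commuting functions in [Ng].

## 2. Notation and quoted results

Let $f,g$ be commuting transcendental entire functions. Put $h=f\circ g$ and $J=J(h)$. For $s\in\mathbb N_0^2$, put $f_s=f^{s_1}\circ g^{s_2}$ and $|s|=s_1+s_2$.

**(T1)** [Be1] The set $J$ is perfect, completely invariant under $h$, and equal to the closure of the repelling periodic points. It is either $\mathbb C$ or nowhere dense. It contains no isolated Jordan arc (Töpfer).

**(T2)** (Pólya; see [Cl].) If $\Xi$ is transcendental entire, there is $r_0$ such that $M(4r,k\circ\Xi)\ge M(M(r,\Xi),k)$ for all $r\ge r_0$ and all entire $k$.

**(T3)** (Ahlfors; see [Be2].) Fix five discs with disjoint closures. A family of holomorphic functions on a domain is normal if no member maps a subdomain conformally onto one of these discs.

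**(T4)** [EL, Lemma 1] If $f\in\mathcal B$, then $|zf'(z)/f(z)|\to\infty$ as $|f(z)|\to\infty$.

**(T5)** [NPS, Theorem 2.2] Let $u\not\equiv0$ be harmonic on $\overline{\mathbb D}$ with $u(0)=0$. Put $\beta=\log\bigl(\max_{|z|\le1}|u|/\max_{|z|\le1/2}|u|\bigr)$. Then $\{u>0\}$ has area at least $c/\log\max(\beta,3)$, with $c>0$ absolute.

**(T6)** Let $X$ be holomorphic with $|X|\le1$ on $D(\omega,\rho)$, and let $|X|\ge e^{-N}$ somewhere in $D(\omega,\rho/4)$. Then $X$ has at most $CN$ zeros $a_j$ in $D(\omega,\rho/2)$, and
$$|X'/X|(\zeta)\le CN/\rho+\sum_j|\zeta-a_j|^{-1}\qquad\text{on }D(\omega,\rho/4).$$
This follows by dividing by the Blaschke product of these zeros and applying Harnack's inequality.

Both $f$ and $g$ map repelling periodic points of $h$ to such points, so they map $J$ into $J$. If $f(z)\in J$, then $h(z)\in J$, so $z\in J$. The same holds for $g$. Hence $f_s^{-1}(J)=J$ for all $s$.

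## 3. Discreteness, and proof of Theorem B

**Proposition 1.** *Let $D$ be a domain meeting $J$. There is $\varepsilon>0$ such that every holomorphic $\phi:D\to\mathbb C$ with $|\phi-\mathrm{id}|<\varepsilon$ that satisfies some relation $f_s\circ\phi=f_t$ is the identity.*

*Proof.* Suppose that such maps $\phi_n\ne\mathrm{id}$ converge uniformly to the identity.

*Step 1: a periodic point is moved.* Let $p\in D$ be a repelling fixed point of an iterate $H$ of $h$, and suppose $\phi_n(p)=p$. After composing the relation on the left, we may assume $f_s=H^N$. Then $f_t$ fixes $p$ and commutes with $H$, so it is linear in the Koenigs coordinate of $H$. Hence $\phi_n$ is linear too. For large $n$ it therefore has no other fixed point in a fixed neighbourhood of $p$.

Consider two nearby repelling periodic points, neither a Picard exceptional value of $h$, and pass to a subsequence. We obtain $p$ and $H$ with $\phi_n(p)\neq p$ for all $n$, and with $H^{-1}(p)$ infinite.

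*Step 2: a line of translations.* Let $\Lambda=H'(p)$. Let $\Phi$ be an entire function with $\Phi(\Lambda w)=H(\Phi(w))$, $\Phi(0)=p$ and $\Phi'(0)\ne0$. Put $\Phi_s=f_s\circ\Phi$, so that $\Phi_s(\Lambda w)=H(\Phi_s(w))$.

Let $\mathcal E$ be the class of local holomorphic maps $\theta$ satisfying some relation $\Phi_s\circ\theta=\Phi_t$. It is closed under composition, inversion and conjugation by $w\mapsto\Lambda w$. The numbers $b$ for which $w+b$ is a locally uniform limit on $\mathbb C$ of members of $\mathcal E$ form a closed subgroup $\mathcal T$ of $\mathbb C$.

Near $0$ put $\theta_n=\Phi^{-1}\circ\phi_n\circ\Phi$. Choose $k_n\to\infty$ with $1\le|\Lambda^{k_n}\theta_n(0)|<|\Lambda|$. Along a subsequence, $\Lambda^{k_n}\theta_n(\Lambda^{-k_n}w)\to w+a$ with $a\ne0$. So $\mathcal T$ contains all $\Lambda^{-j}a$, and hence a line. After rotating the $w$-plane, $\mathbb R\subset\mathcal T$.

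*Step 3: an invariant set.* We find a set $Z\not\subset\mathbb R$ with empty interior such that
$$Z+\mathbb R=Z=\Lambda Z=\Phi^{-1}(\Phi(Z)).\tag{1}$$
If $J\ne\mathbb C$, take $Z=\Phi^{-1}(J)$. It is closed and invariant under $\mathcal E$, and $Z\ne\mathbb R$ by (T1).

If $J=\mathbb C$, let $Z$ be the set of $w$ for which there is $\rho>0$ with
$$|\Phi(\Lambda^jw)|\ge M(|\Lambda|^j\rho,\Phi)\quad\text{for all large }j.\tag{2}$$
This set contains no preimage of a periodic point of $H$. So it has empty interior and $0\notin Z$. The last two equalities in (1) are clear.

Apply (T2) with $\Xi=\Phi$ and $k=f_s\circ H^{j-l}$. For $l_0(\rho)\le l\le j$ this gives
$$|\Phi_s(\Lambda^jw)|\ge M(|\Lambda|^j\rho,\Phi_s)\ \Longrightarrow\ |\Phi(\Lambda^lw)|\ge M(|\Lambda|^l\rho/4,\Phi).\tag{3}$$
Thus any limit of maximum points of $|\Phi(\Lambda^jw)|$ on $|w|=1$ belongs to $Z$, and $Z\neq\emptyset$.

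Let $w$ satisfy (2) and let $b\in\mathbb R$. Fix $R>4|b|+|w|$, and fix $i\geq0$ with $|\Lambda|^i\rho\ge R$. Let $\theta\in\mathcal E$ be close to translation by $b$ on $D(0,2R)$. We may assume that in its relation $f_t=H^N$. Since $\theta(D(0,R))\supset D(0,R/2)$, for large $j$ we have
$$|\Phi_s(\Lambda^j\theta(w))|=|\Phi_t(\Lambda^jw)|\ge M(|\Lambda|^{j-i}R,\Phi_t)\ge M(|\Lambda|^{j-i}R/2,\Phi_s).$$
By (3), $\theta(w)$ satisfies (2) with a constant and a starting index independent of $\theta$. In the limit, $w+b\in Z$. This proves (1), and $Z\not\subset\mathbb R$ because $0\notin Z$.

*Step 4: contradiction.* By (1), $Z$ is invariant under translation by both $\mathbb R$ and $\Lambda\mathbb R$. So $\Lambda$ is real, and $Z$ contains infinitely many horizontal lines accumulating at $\mathbb R$.

Let $\Phi(w_1)=p$, and let $\iota$ be the germ at $w_1$ with $\Phi\circ\iota=\Phi$ and $\iota(w_1)=0$. Locally $\iota^{-1}(Z)=Z$. Since $\operatorname{Im}Z$ has empty interior, $\operatorname{Im}\iota$ is constant on each horizontal segment of $Z$ near $w_1$. Since $\iota$ is open, infinitely many such segments accumulate at $w_1$. Hence $\operatorname{Im}\iota'\equiv0$, and $\iota$ is affine with real derivative. As $\Phi$ is nonconstant, $\iota'=\pm1$.

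So the infinite set $\Phi^{-1}(p)$ is one orbit of a group of maps $\pm w+b$ preserving $\Phi$. Thus $\Phi$ has a period group $b_0\mathbb Z\ne0$, and $\Phi^{-1}(p)$ consists of at most two cosets. Then $\Phi^{-1}(H^{-1}(p))=\Lambda^{-1}\Phi^{-1}(p)$ has $O(r)$ points in $D(0,r)$. But it contains infinitely many cosets of $b_0\mathbb Z$, a contradiction. ∎

**Proof of Theorem B.** Let $p$ be a repelling fixed point of some $h^k$. The points $p_n=f^n(p)$ lie in the discrete set of fixed points of $h^k$. So either $p_n\to\infty$ or two of them coincide.

Suppose $p_n\to\infty$. Take a periodic cycle of $g$ not containing $p$, and a small disc $D$ about $p$ that avoids it. For $k\mid n$, let $h^{-n}$ be the inverse branch on $D$ fixing $p$. Then $f^n\circ h^{-n}$ is an inverse branch of $g^n$, so it is univalent and omits the cycle. Koebe's theorem gives
$$0<|(f^n)'(p)|/|p_n|\le C|(h^n)'(p)|.$$
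The right side grows exponentially. By (T4) and the chain rule, the middle term grows faster than any exponential. This is a contradiction.

Hence $p_{m+N}=p_m$ for some positive multiples $m,N$ of $k$. Applying $g^m$ gives $f^N(p)=p$, and then $g^N(p)=p$. In the Koenigs coordinate of $h^k$, the maps $f^N$ and $g^N$ are multiplications by numbers $\lambda,\mu\ne0$. By Proposition 1 these generate a discrete subgroup of $\mathbb C^*$, which has rank at most one. So $\lambda^a=\mu^b$ for some $(a,b)\ne(0,0)$. Since $f_s\neq\mathrm{id}$ for $s\ne0$, we may take $a,b>0$. Then $f^{Na}=g^{Nb}$. ∎

## 4. An invariant potential

From now on $f,g$ satisfy the hypotheses of Theorem A. The positive constants $c,C$ depend only on $f,g$ and may change from line to line. Put $B_k(x)=\log M(e^x,k)$, a convex function of $x$.

**Lemma 2.** *For large $r$, $M(r,g)\le M(8^3r,f)$ and $M(r,f)\le M(8^3r,g)$.*

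*Proof.* Put $b_t=B_{f_t}$ and $c_0=\log8$. For $e\in\{(1,0),(0,1)\}$, all $t$, and $x\ge x_0$, (T2) gives
$$b_{t+e}(x)\le b_t(b_e(x)),\qquad b_t(b_e(x)+c_0)\le b_{t+e}(x+c_0).\tag{4}$$
By induction, every composition $W$ of $t_1$ copies of $B_f$ and $t_2$ copies of $B_g$ satisfies $b_t(x)\le W(x)\le b_t(x+c_0)-c_0$. The functions $b_e(x)/x$ are eventually increasing. Hence
$$b_t(\kappa x+c_0)\ge\kappa\, b_t(x)\qquad(\kappa\ge1,\ x\ge x_0).\tag{5}$$

The order hypotheses give $A>1$ with $B_f(Ax)\ge AB_g(x)$ for $x\ge x_0$. Therefore
$$B_f^n(B_g^n(x))\le B_g^n(B_f^n(x+c_0))\le B_f^n(AB_f^n(x+c_0)),$$
and so
$$b_{(0,n)}(x)\le A\,b_{(n,0)}(x+2c_0).\tag{6}$$

Suppose that $B_g(x)\ge B_f(x+3c_0)$ for some $x\ge x_0$. Put $\kappa=B_g(x)/B_f(x+c_0)>1$. By (4) and (5), for all $t$,
$$b_{t+(0,1)}(x+c_0)\ge b_t(B_g(x)+c_0)\ge\max\{\kappa\, b_{t+(1,0)}(x+c_0),\ b_{t+(1,0)}(x+3c_0)\}.$$
Use the first bound $n-1$ times and the second once. This gives $b_{(0,n)}(x+c_0)\ge\kappa^{n-1}b_{(n,0)}(x+3c_0)$, which contradicts (6) for large $n$. The other inequality is symmetric. ∎

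Let $\hat M(r)=\max\{M(r,f),M(r,g)\}$ and fix a large $R_0$. Choose a continuous function $\alpha$ that vanishes on $[0,R_0]$, increases strictly afterwards, and satisfies $\alpha(\hat M(r))=\alpha(r)+1$ for $r\ge R_0$. Then $\alpha(|f_s(z)|)-|s|$ is nonincreasing in $s$. Define
$$v(z)=\inf_s\bigl(\alpha(|f_s(z)|)-|s|\bigr)\in[-\infty,\infty).$$
The function $v$ is upper semicontinuous, and
$$v(z)\le\alpha(|z|),\qquad v\circ f=v\circ g=v+1.$$

**Lemma 3.** *(a) For large $r$, the circle $|z|=C_0r$, where $C_0=8^4$, contains a point with $v\ge\alpha(r)$.*

*(b) If $v$ attains its maximum over a domain $\Omega$, then it is constant on $\Omega$.*

*Proof.* (a) By (T2) and Lemma 2, $M(C_0r,k\circ\Xi)\ge M(C_0\hat M(r),k)$ for $\Xi\in\{f,g\}$, all entire $k$ and all large $r$. Hence $M(C_0r,f_s)\ge\hat M^{|s|}(r)$. The compact subsets $\{\alpha(|f_s|)-|s|\ge\alpha(r)\}$ of the circle are thus nonempty, and they decrease with $s$. Take a point in their intersection.

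(b) Let $z_0$ be a maximum point, and suppose $v(z_1)<v(z_0)$ for some $z_1\in\Omega$. Then $r_j=|h^j(z_0)|\to\infty$, and $v\le\alpha(r_j)$ on $h^j(\Omega)$. By (a), $h^j/r_j$ omits a value of modulus $2C_0$ and a value of modulus $3C_0$. So a subsequence converges to a holomorphic function of modulus $1$ at $z_0$.

On the other hand, there are $j_0$ and $a\in(R_0,\alpha^{-1}(v(z_0)+2j_0))$ with $|h^{j_0}|\le a$ near $z_1$. Since $\hat M^n(a)/\hat M^n(b)\to0$ for $R_0<a<b$, the limit function vanishes near $z_1$. This is a contradiction. ∎

In particular $v$ is finite somewhere, so $f^m=g^n$ implies $m=n$.

We now pass to logarithmic coordinates. Write $\hat k=k\circ\exp$ for entire $k$, and put $V=v\circ\exp$ and $T(\zeta)=\zeta+2\pi i$. A *symmetry of degree* $d\in\mathbb Z$ is a holomorphic map $\phi$ on a domain such that
$$\hat f_{s+(d,0)}\circ\phi=\hat f_{s+(0,d)}\qquad\text{whenever $s_1,s_2$ are large.}$$
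The following properties are immediate.

- Symmetries preserve $V$.
- Degrees add under composition and change sign under inversion. The map $T$ has degree $0$.
- Conjugation by a univalent branch of $\log\hat f$ preserves symmetries and their degrees.
- If the identity has a degree $d\ne0$, then $f^{|d|}=g^{|d|}$.

## 5. A symmetry of degree one

Put $B=B_f$. Let $\nu$ and $\nu_g$ be the right derivatives of $B$ and $B_g$. For large $x$,
$$\nu(x-1)\le B(x)\le2x\nu(x),\qquad e^{cx}\le B(x),\,\nu(x)\le e^{Cx}.\tag{7}$$

Call a large $x$ *good* if $|\nu(x+t)-\nu(x)|\le\nu(x)^{2/3}$ for $|t|\le\nu(x)^{-2/3}$, and likewise for $\nu_g$. The large $x$ that are not good form a set of finite measure. Indeed, a point where the condition fails and $2^j\le\nu<2^{j+1}$ lies in an interval of length $2\cdot2^{-2j/3}$ across which $\min(\nu,2^{j+2})$ increases by at least $2^{2j/3}$. Such points therefore have measure $O(2^{-j/3})$.

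For good $x$ put
$$y=B(x),\qquad L=y^{1/4},$$
and choose $\xi$ with $\operatorname{Re}\xi=x$ and $|\hat f(\xi)|=e^y$. Asymptotic notation refers to $x\to\infty$ and is uniform on the stated sets. By (7), $L=o(\nu(x)^{1/3})$.

**Lemma 4.** *On $D(\xi,2L/\nu(x))$ there are branches $F=\log\hat f$ and $G=\log\hat g$ such that $F'$ and $G'$ are both $(1+o(1))\nu(x)$, and $G(\xi)=F(\xi)+O(1)$.*

*Proof.* Write $\nu=\nu(x)$ and $\nu_g=\nu_g(x)$. We have $|B(x+t)-y-\nu t|\le1$ for $|t|\le\nu^{-2/3}$. So the function $e^{-w}\hat f(\xi+w/\nu)/\hat f(\xi)$ is bounded by $e$ for $|w|\le\nu^{1/3}$, and equals $1$ at $0$. Cauchy's estimate gives the assertion for $F$.

Fix $t\in\mathbb R$. By Lemma 3(a) there is a point $\xi_t=\xi+(t+i\theta+o(1))/\nu$, with $|\theta|\le\pi$, such that $v(\hat f(\xi_t))\ge\alpha(e^{y+t}/C_0)$. Since $v\circ g=v\circ f$, we get $\log|\hat g(\xi_t)|\ge y+t-\log C_0$. Hence, for large good $x$,
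$$B_g(x+t/\nu)\ge B(x)+t-C,$$
with $C$ independent of $t$. The same holds with $f$ and $g$ interchanged. Taking $t=0$ gives $B_g(x)=y+O(1)$.

If $\nu_g\le\nu$, then also $B_g(x+t/\nu)\le B_g(x)+t\nu_g/\nu+1$, so $t(1-\nu_g/\nu)\le C$. The other case is symmetric. As $t$ is arbitrary, $\nu_g/\nu\to1$.

Finally, $e^{-w}\hat g(\xi_0+w/\nu_g)/\hat g(\xi_0)$ is bounded by a constant for $|w|\le\nu_g^{1/3}/2$. This gives the assertion for $G$. ∎

Put $\omega=F(\xi)$, so that $\operatorname{Re}\omega=y$. On $D(\omega,L)$ define
$$\Psi=G\circ F^{-1}.$$
Then $\Psi'=1+o(1)$ and $\Psi(\omega)=\omega+O(1)$. Commutation gives $\hat f\circ\Psi=\hat g$, so $\Psi$ is a symmetry of degree $1$. The commutator
$$\sigma=T^{-1}\circ\Psi\circ T\circ\Psi^{-1}$$
is defined on $D(\omega,L/2)$ and satisfies $\hat f\circ\sigma=\hat f$.

We call $x$ *closed* if $\sigma=\mathrm{id}$ for some choice of $\xi$. Our goal is to find arbitrarily large closed $x$.

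**Lemma 5.** *If $u=\operatorname{Re}\zeta_0$ is large, there is $\zeta_*\in D(\zeta_0,4)$ such that $V$ is not constant near $\zeta_*$, and $\hat f$ is injective on $D(\zeta_*,e^{-Cu})$.*

*Proof.* Choose a good $x\in[u,u+1]$, and $\xi$ with $|\operatorname{Im}(\xi-\zeta_0)|\le\pi$. By Lemma 3(a) and the bound $v(z)\le\alpha(|z|)$, the function $V$ is nonconstant on $D(F(\xi),C)$. Since $V\circ F=V+1$, it fails to be locally constant at some $\zeta_*=\xi+O(1/\nu(x))$. By Lemma 4, $\hat f$ is injective on $D(\zeta_*,1/\nu(x))$. Now use (7). ∎

We call $\zeta_*$ a *base point*. If $\sigma\ne\mathrm{id}$, then every base point in $D(\omega,L/2)$ satisfies
$$|\sigma(\zeta_*)-\zeta_*|\ge e^{-Cy}.\tag{8}$$

## 6. Rigidity by reflection

The next lemma concerns a sequence of configurations; the index is suppressed.

**Lemma 6.** *Suppose $V$ is not constant near $\zeta_*$. Let $\eta$ be a symmetry on $D(\zeta_*,r)$ with $\eta-\mathrm{id}=(1+o(1))a$, where $a\ne0$ and $R=r/|a|\to\infty$.*

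*(a) There is a univalent $\chi$ on $D(\zeta_*,r/5)$ with $\chi(\zeta_*)=0$, $\chi'=(1+o(1))i/a$ and $\chi\circ\eta=\chi+i$.*

*(b) For any such $\chi$, and any symmetry $\phi$ on $D(\zeta_*,r)$ with $\phi-\mathrm{id}=o(r)$, there is a real $\beta$ such that*
$$|\chi\circ\phi-\chi-i\beta|\le e^{-cR}\qquad\text{on }D(\zeta_*,r/15).$$

*Proof.* (a) We use the usual quasiconformal construction of Fatou coordinates. In the coordinate $w=i(\zeta-\zeta_*)/a$ we have $\eta(w)=w+i+o(1)$ on $D(0,R)$. Cut off the error smoothly between $|w|=R/2$ and $|w|=3R/4$. This gives a map $\tilde\eta$ of $\mathbb C$ with differential $I+o(1/R)$.

Each orbit spends $O(R)$ steps in $D(0,R)$. So $\chi_0=\lim(\tilde\eta^n-in)$ has differential $I+o(1)$, and $\chi_0\circ\tilde\eta=\chi_0+i$. Subtract a constant so that $\chi_0(0)=0$.

The Beltrami coefficient of $\chi_0^{-1}$ is $o(1)$, and is $i$-periodic on the square $|\operatorname{Re}w|,|\operatorname{Im}w|<R/3$. Extend it periodically to the vertical strip, and by zero elsewhere. Let $k$ be the quasiconformal map with this coefficient that fixes $0$ and $i$. It commutes with $w\mapsto w+i$.

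With $n=\lfloor R\rfloor$, the maps $k(nw)/n$ fix $0$ and $i$ and have dilatation tending to $1$, so they tend to the identity. Thus $\chi=k\circ\chi_0$ is conformal on $D(0,R/4)$, with $\chi-\mathrm{id}=o(R)$. Cauchy's estimate finishes (a).

(b) Put $\rho=R/7$, $W=V\circ\chi^{-1}$ and $\tilde\phi=\chi\circ\phi\circ\chi^{-1}=\mathrm{id}+X$. On $D(0,\rho)$ we have $X=o(R)$ and $X'=o(1)$. The function $W$ is $i$-periodic and invariant under $\tilde\phi$. By Lemma 3(b),
$$m(t)=\max\{W(w):|\operatorname{Re}w|\le t,\ |\operatorname{Im}w|\le1\}$$
is strictly increasing for $0\le t\le\rho/2$. So $W<m(t)$ where $|\operatorname{Re}w|<t$, while $W=m(t)$ along a progression $w_n=w_0+in$ on one of the lines $\operatorname{Re}w=\pm t$.

Two of the three values $t=\rho/10,\ \rho/10+1,\ \rho/10+2$ give the same sign. By symmetry we may take it to be $+$. Fix one of these two values.

Invariance of $W$ gives $\operatorname{Re}\tilde\phi^{\pm1}(w_n)\ge t$. Hence $U(\tau)=\operatorname{Re}X(t+i\tau)$ is nonnegative at $\tau=\operatorname{Im}w_n$. It is nonpositive at $\tau=\operatorname{Im}\tilde\phi^{-1}(w_n)$, because $\operatorname{Re}\tilde\phi$ increases along horizontal lines. So $U$ has a zero in every subinterval of $[-\rho/4,\rho/4]$ of length $2$.

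By reflection,
$$U(\tau)=\tfrac12\bigl(X(t+i\tau)+\overline{X(t+i\bar\tau)}\bigr)$$
is holomorphic and bounded by $R$ for $|\tau|<4\rho/5$. Dividing by the Blaschke factors of at least $cR$ of its zeros gives $|U|\le e^{-cR}$ on $[-\rho/4,\rho/4]$.

Thus $|\operatorname{Re}X|\le e^{-cR}$ on the long sides of a rectangle of height $\rho/2$ and width $1$ or $2$. Seen from points with $|\operatorname{Im}w|\le\rho/5$, the short sides have exponentially small harmonic measure. So the same bound, with a smaller $c$, holds at those points.

It follows that $|X'|\le e^{-cR}$ on a segment of the middle line of length $\rho/3$. Hence $|X-i\beta|\le e^{-cR}$ on that segment, for some real $\beta$. The two-constants theorem extends this bound, again with a smaller $c$, to $D(0,\rho/2)$. This proves (b). ∎

Apply (b) with $\eta=T$, $\chi=(\zeta-\zeta_*)/2\pi$, $\phi=\Psi$ and a base point $\zeta_*\in D(\omega,4)$. We obtain a real $\beta=O(1)$ with
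$$\Psi(\zeta)=\zeta+i\beta+O(e^{-cL})\qquad\text{on }D(\omega,L/16).\tag{9}$$

**Lemma 7.** *Let $x\to\infty$ through good values, and let $D(\omega',K)\subset D(\omega,L/20)$ with $K\to\infty$. Suppose there is a symmetry $\eta$ on $D(\omega',K)$ with $\eta-\mathrm{id}=(1+o(1))a$ and $0<|a|\le y^{-2}$. Then $\sigma=\mathrm{id}$ eventually.*

*Proof.* Apply Lemma 6 at a base point $\zeta_*\in D(\omega',4)$ with $r=K/2$, so that $R\ge y^2$. By (9), $T$ and $\Psi$ move points by $O(1)=o(r)$. In the coordinate $\chi$ they are therefore translations up to an error $e^{-cy^2}$. Their commutator then satisfies $|\sigma(\zeta_*)-\zeta_*|\le e^{-cy^2}$. By (8), $\sigma=\mathrm{id}$. ∎

## 7. Existence of closed radii

**Proposition 8.** *If $f$ and $g$ have no common iterate, there are arbitrarily large closed $x$.*

Suppose that no large good $x$ is closed, and let $x\to\infty$ through good values. Put $\ell=L/10^4$ and $D_j=D(\omega,j\ell)$.

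### 7.1. A very small symmetry of nonzero degree

We construct a symmetry $\phi$ of nonzero degree with
$$|\phi-\mathrm{id}|\le e^{-y^3}\qquad\text{on }D_{40}.\tag{10}$$

*Two symmetries near the identity.* Dirichlet's theorem gives $1\le k\le y^{21}$ with $\operatorname{dist}(k\beta,2\pi\mathbb Z)\le2\pi y^{-21}$. Compose $k$ copies of $\Psi$, inserting powers of $T$ to keep every partial displacement as small as possible. By (9), this gives a symmetry $\Theta$ of degree $k$. On $D_{500}$, the maps $\Theta^{\pm1}$ and $\sigma^{\pm1}$ are within $\epsilon=y^{-20}$ of the identity in the $C^1$ norm.

Take a base point $\zeta_*\in D(\omega,4)$. Write $\{\eta,\vartheta\}=\{\sigma,\Theta\}$, where $\eta$ moves $\zeta_*$ at least as far as $\vartheta$ does. Put $a=\eta(\zeta_*)-\zeta_*$. By (8), $e^{-Cy}\le|a|\le\epsilon$.

The $C^1$ bounds allow us to apply Lemma 6 with $r=y^{10}|a|$. We obtain $\chi$ and a real $t_0$, with $|t_0|\le1+o(1)$, such that
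$$\chi\circ\eta=\chi+i,\qquad\chi\circ\vartheta=\chi+it_0+O(e^{-cy^{10}})\qquad\text{on }D(\zeta_*,r/15).\tag{11}$$
If $\vartheta=\sigma$, then $|t_0|\ge e^{-Cy}$ by (8).

*Spreading (11) to a large disc.* Let $\Delta u=u\circ\eta-u$ and $m=\lfloor y^9\rfloor$. For $|t|\le\frac12$ define
$$I_t=\sum_{j=0}^m\binom tj\Delta^j\mathrm{id}.$$
By Cauchy's estimate, $\Delta$ multiplies the supremum norm by at most $2m\epsilon$ if the radius of the disc is reduced by $1/m$. Also $|\binom tj|\le|t|$ for $j\ge1$. Hence
$$|I_t-\mathrm{id}|\le2\epsilon|t|\qquad\text{on }D_{400}.\tag{12}$$

For $\zeta\in D(\zeta_*,|a|)$, the function $P(t)=\chi^{-1}(\chi(\zeta)+it)$ is holomorphic for $|t|\le y^{10}/7$, with $|P-\zeta_*|\le1$. It satisfies $P(j)=\eta^j(\zeta)$. So $I_t(\zeta)$ is its interpolation polynomial at the nodes $0,\dots,m$. Hermite's remainder formula gives
$$|P(t)-I_t(\zeta)|\le2\Bigl(\frac{m+1}{y^{10}/7-m}\Bigr)^{m+1}\le e^{-m}.$$

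Let $t,t'\in[-\frac12,\frac12]$ be such that $n=t+t_0-t'$ is an integer; then $|n|\le2$. The holomorphic function
$$\eta^{-n}\circ\vartheta\circ I_t-I_{t'}$$
is $O(e^{-m})$ on $D(\zeta_*,|a|)$ by (11), and is bounded by $1$ on $D_{300}$.

Since $|a|\ge e^{-Cy}$, the small disc has harmonic measure at least $c/y$ in $D(\zeta_*,200\ell)$, seen from $D(\zeta_*,100\ell)$. By the two-constants theorem, the function is at most $e^{-cy^8}$ on the latter disc. Consequently, on $D_{50}$,
$$\eta^{-n}\circ\vartheta\circ I_t=I_{t'}\circ\gamma,\qquad|\gamma-\mathrm{id}|\le e^{-y^7}.\tag{13}$$

*A long word.* Choose integers $p$ and $1\le q\le e^{y^3}$ with $|qt_0-p|\le e^{-y^3}$. Let $\tau_j\in[-\frac12,\frac12)$ be congruent to $jt_0$ modulo $1$, and put $n_j=\tau_{j-1}+t_0-\tau_j$. Then $\sum_{j=1}^qn_j=p$. By (13) and induction,
$$\phi:=(\eta^{-n_q}\circ\vartheta)\circ\dots\circ(\eta^{-n_1}\circ\vartheta)=I_{\tau_q}\circ\gamma_q\circ\dots\circ\gamma_1$$
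is defined on $D_{40}$. By (12), it is within $2\epsilon e^{-y^3}+qe^{-y^7}$ of the identity. This gives (10).

If $\vartheta=\Theta$, the degree of $\phi$ is $qk\neq0$. If $\vartheta=\sigma$, the degree is $-pk$, and $p\ne0$ because $|t_0|\ge e^{-Cy}$.

After passing to a subsequence, one of the following two cases holds for all our $x$.

### 7.2. Fast growth

Assume that $\nu(u+\ell)\ge y^5\nu(u)$ for both $u=y-6\ell$ and $u=y-\ell$. Put $X=\phi-\mathrm{id}$.

*A lower bound for $X$.* Fix five discs that meet $J$ and have disjoint closures. We claim that, for large $x$, $\hat f$ maps some domain $\Omega\subset D(\omega-6\ell,4\ell)$ conformally onto one of them.

Otherwise, by (T3), a subsequence of the functions $\hat f(\omega-6\ell+\ell w)$ converges on $|w|<4$. The limit is $\infty$, since there are maximum modulus points with $w\to0$. Harnack's inequality for $\log|\hat f|$ then gives $B(y-4\ell)\le CB(y-6\ell)$. But (7) gives
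$$B(y-4\ell)\ge\nu(y-5\ell)\ge y^5\nu(y-6\ell)\ge\tfrac12y^4B(y-6\ell).$$
This proves the claim.

Put $N=2B(y-\ell)$. Within distance $1$ of $\Omega$ we have $|\hat f'|\le e^{N/2}$. If $|X|\le e^{-N}$ on $\Omega$, then $\hat f\circ\phi\circ(\hat f|_\Omega)^{-1}$ is within $e^{-N/2}$ of the identity on one of the five fixed discs. By Proposition 1 it is the identity. Since $\phi$ has nonzero degree, $f$ and $g$ would have a common iterate.

So $|X|\ge e^{-N}$ somewhere in $D_{10}$. By (7) and our assumption, $N\le4y^{-4}\nu(y)$ and $\log N\le Cy$.

*Passing to the next level.* Apply (T6) on $D_{40}$, and let $a_1,\dots,a_n$ be the zeros it provides, with $n\le CN$. Remove from $[y,y+1]$ the points within $1/(10n)$ of some $\operatorname{Re}a_j$. What remains has measure at least $4/5$, and the integral of $\sum_j|u-\operatorname{Re}a_j|^{-1}$ over it is at most $CN\log N$. So there is a good $x_1\in[y,y+1]$ such that, with $\nu_1=\nu(x_1)$,
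$$N+\sum_j|x_1-\operatorname{Re}a_j|^{-1}\le CN\log N\le Cy^{-3}\nu_1.$$

Let $y_1,L_1,\xi_1,F_1,\omega_1$ be the data of Section 5 for $x_1$, chosen with $|\operatorname{Im}(\xi_1-\omega)|\le\pi$. On $D(\xi_1,2y/\nu_1)$ the function $X$ has no zeros, and $|X'/X|\le Cy^{-3}\nu_1$. Hence $X=(1+o(1))X(\xi_1)$ there.

By (7), $e^{cy}\le y_1\le e^{Cy}$, so $y\le L_1/20$. On $D(\omega_1,y)$ the symmetry $F_1\circ\phi\circ F_1^{-1}$ has displacement $(1+o(1))\nu_1X(\xi_1)$. By (10),
$$0<|\nu_1X(\xi_1)|\le e^{Cy-y^3}\le y_1^{-2}.$$
Lemma 7 shows that $x_1$ is closed, a contradiction.

### 7.3. Slow growth

Assume that $\nu(u+\ell)<y^5\nu(u)$ for $u=y-6\ell$ or for $u=y-\ell$. Now put $X=\sigma-\mathrm{id}$ and $K=\log y$. We show that Lemma 7 applies with $\eta=\sigma$.

*$X$ is nearly vertical outside a small set.* By the pigeonhole principle, $[u,u+\ell]$ contains an interval $[x_2-2K,x_2+2K]$ on which $\nu$ varies by a factor of at most $1+y^{-1/5}$. Put $\nu_2=\nu(x_2)$. Choose a maximum point $\omega_2$ of $|\hat f|$ on $\operatorname{Re}\zeta=x_2$ with $|\operatorname{Im}(\omega_2-\omega)|\le\pi$. The function
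$$Q(\zeta)=e^{-\nu_2(\zeta-\omega_2)}\hat f(\zeta)/\hat f(\omega_2)$$
satisfies $Q(\omega_2)=1$, and $\log|Q|\le2Ky^{-1/5}\nu_2$ on $D(\omega_2,2K)$. By (T6),
$$\iint_{D(\omega_2,K/2)}|Q'/Q|\le CK^2y^{-1/5}\nu_2\le y^{-1/6}\nu_2.$$

Since $\hat f\circ\sigma=\hat f$, we have $|Q\circ\sigma|=|Q|e^{-\nu_2\operatorname{Re}X}$. Thus, almost everywhere,
$$\nu_2\frac{|\operatorname{Re}X(\zeta)|}{|X(\zeta)|}\le\int_0^1|Q'/Q|(\zeta+tX(\zeta))\,dt.$$
The maps $\mathrm{id}+tX$ are $C^1$-close to the identity. Integrating gives
$$\iint_{D(\omega_2,K/3)}|\operatorname{Re}X|/|X|\le2y^{-1/6}.$$
Fix a small $\delta>0$. Then $|\arg(-X^2)|\le\delta$ on $D(\omega_2,K/3)$, outside a set $E$ of area $O_\delta(y^{-1/6})$.

*$X$ is nearly vertical everywhere.* The harmonic functions $u_\pm=\pm\operatorname{Im}(-e^{\mp2i\delta}X^2)$ are bounded by $1$. Outside $E$ they satisfy $u_\pm\le-|X|^2\sin\delta$. Suppose that one of them vanishes at a point $\zeta_0\in D(\omega_2,K/4)$.

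Apply the sub-mean inequality for $\log|X|\le0$ on a disc of radius $5$ about a base point in $D(\zeta_0,4)$. By (8), $|X|\ge e^{-Cy}$ on at least half of $D(\zeta_0,\frac12)$, and hence at a point of that disc outside $E$. So the quantity $\beta$ in (T5), for the disc $D(\zeta_0,1)$, is $O_\delta(y)$.

By (T5), the function is positive on a set of area at least $c/\log y$. This set lies in $E$, which is impossible for large $y$.

Hence $u_\pm<0$ on $D(\omega_2,K/4)$. This means that $X\ne0$ and $|\arg(-X^2)|<2\delta$ there. As $\delta$ is arbitrary, $\log X$ has oscillation $o(1)$ on $D(\omega_2,K/8)$. Also $0<|X(\omega_2)|\le y^{-20}$. Lemma 7 with $\eta=\sigma$ gives $\sigma=\mathrm{id}$, a contradiction.

This proves Proposition 8. ∎

## 8. Proof of Theorem A

We saw in Section 4 that $f^m=g^n$ forces $m=n$. So assume that $f$ and $g$ have no common iterate.

The map $(f,g)$ sends $\mathbb C$ into an irreducible component of the analytic curve $\{(u,w):g(u)=f(w)\}$. Let $(\pi_1,\pi_2):\Sigma\to\mathbb C^2$ be the normalization of that component. Lift $(f,g)$ to $k:\mathbb C\to\Sigma$, so that
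$$f=\pi_1\circ k,\qquad g=\pi_2\circ k.$$
The surface $\Sigma$ is noncompact and not hyperbolic, so it is $\mathbb C$ or $\mathbb C^*$.

By Proposition 8, let $x\to\infty$ through closed values. Put $r=e^x$ and $M=M(r,f)$. The map
$$(f,g)\circ\exp\circ F^{-1}(\zeta)=(e^\zeta,e^{\Psi(\zeta)})$$
is $2\pi i$-periodic on $D(\omega,10)$. The normalization is injective outside a countable set, so $k\circ\exp\circ F^{-1}$ is periodic as well. It defines a holomorphic right inverse $\lambda$ of $\pi_1$ on the annulus $M/3<|u|<3M$, with $\lambda(e^\omega)=k(e^\xi)$.

Thus $\Gamma=\lambda(\{|u|=2M\})$ is a Jordan curve, and $\pi_1$ maps it homeomorphically onto the circle $|u|=2M$. It is disjoint from the connected set $k(\{|z|\le r\})$.

**Case 1: $\Gamma$ bounds a disc in $\Sigma$ for arbitrarily large $x$.** By the argument principle, $\pi_1$ maps that disc conformally onto $D(0,2M)$. The inverse extends $\lambda$. So the disc contains $k(e^\xi)$, and hence all of $k(\{|z|\le r\})$.

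It follows that $\pi_1$ is injective on $k(\mathbb C)$, which omits at most one point of $\Sigma$. Hence $\pi_1:\Sigma\to\mathbb C$ is biholomorphic. The entire function $\psi=\pi_2\circ\pi_1^{-1}$ satisfies $\psi(e^\zeta)=e^{\Psi(\zeta)}$. So $|\psi(u)|\le C|u|$ on arbitrarily large circles, and $\psi$ is affine.

We have $g=\psi\circ f$, and commutation gives $f\circ\psi=\psi\circ f$. Suppose that $\psi$ has a fixed point, and move it to $0$. Then $\psi(z)=az$ and $f(az)=af(z)$. The Taylor series of $f$ shows that $a^m=1$ for some $m\geq1$. This gives $g^m=f^m$, which is excluded. Therefore $\psi(z)=z+c$ with $c\ne0$, and this is the second alternative of the theorem.

**Case 2: $\Sigma=\mathbb C^*$ and $\Gamma$ separates $0$ from $\infty$ for all large $x$.** Since $|\pi_1|=2M\to\infty$ on $\Gamma$, we may assume that these curves tend to $\infty$.

The winding number of $\pi_1$ on each curve is $\pm1$, so $\pi_1$ has only finitely many zeros near $\infty$. The maximum principle for $1/\pi_1$ between the curves shows that $\pi_1$ has a pole at $\infty$. Hence $|k|\le C(1+|f|)$. So $k=e^P$ for a polynomial $P$, of degree $n\geq1$ say.

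The set $\lambda(\{M\le|u|\le2M\})$ is connected and contains both $\Gamma$ and $k(e^\xi)$. Hence $k(e^\xi)\to\infty$, and
$$M=|\pi_1(k(e^\xi))|\le\exp(Cr^n).$$
On the other hand, $k(D(0,r))$ contains a circle $|w|=\exp(-cr^n)$. Thus $|\pi_1(w)|\le|w|^{-C}$ on a sequence of circles shrinking to $0$. So $\pi_1$ is a Laurent polynomial.

Therefore $f=\pi_1\circ\exp\circ P$ has finitely many singular values. Theorem B now gives a common iterate, contrary to our assumption. So Case 2 does not occur, and Theorem A is proved. ∎
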